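# The Bers boundary is fractal

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there is an absolute constant $\varepsilon>0$ such that every open piece of the boundary of every Bers slice of complex dimension $d$ has lower Minkowski dimension and packing dimension at least $2d-1+\varepsilon$. For one-dimensional Bers slices and for the Maskit slice, the same bound holds for Hausdorff dimension.

## 1. Introduction

Let $S$ be a hyperbolic surface of genus $g$ with $m$ punctures. Suppose its Teichmüller space $\mathcal T$ has complex dimension $d=3g-3+m\ge1$. Fix $Y\in\mathcal T$. The Bers embedding $\beta$ maps $\mathcal T$ onto a bounded domain $\mathcal B$ in the space $Q\cong\mathbb C^d$ of bounded holomorphic quadratic differentials on the mirror image of $Y$.

The boundary $\partial\mathcal B$ is conjectured to be fractal, and to be self-similar at pseudo-Anosov fixed points. Miyachi [Mi2, §1] names these conjectures as the goal of his function theory on Teichmüller space. Pictures appear in [KSWY]. The best previous results on the roughness of $\partial\mathcal B$ that I know are these.

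- For the punctured torus, $\partial\mathcal B$ is a Jordan curve (Minsky [Min]). It has a dense set of cusps (Miyachi [Mi1]) and an uncountable dense set of spiral points (Goodman [Go]).
- In higher dimension, $\mathcal T$ has no bounded convex realization (Markovic [Mar], for closed surfaces). Gupta and Seshadri [GS] exclude locally strictly convex boundary points. Liu, Pu and Wang [LPW] exclude locally convex $C^2$ patches, and all locally convex boundary points when $d=2$.

I know of no earlier lower bound, for any $S$ and any notion of dimension, beyond the topological bound $2d-1$.

**Theorem.** *There is an absolute constant $\varepsilon>0$ with the following property. Let $S$ and $Y$ be arbitrary, let $\mathcal U\subset Q$ be an open set meeting $\partial\mathcal B$, and put $E=\partial\mathcal B\cap\mathcal U$.*

1. *The lower Minkowski dimension and the packing dimension of $E$ are at least $2d-1+\varepsilon$.*
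2. *The $(2d-1)$-dimensional Hausdorff measure of $E$ is infinite.*
3. *If $d=1$, the Hausdorff dimension of $E$ is at least $1+\varepsilon$. This also holds for the boundary of the Maskit slice of the punctured torus.*

In particular, no open piece of $\partial\mathcal B$ is covered by countably many Lipschitz hypersurfaces. So in every dimension, $\mathcal B$ has no Lipschitz or locally convex boundary point, in any smooth coordinates.

For $d\ge2$ we do not prove that the *Hausdorff* dimension exceeds $2d-1$. We do not address self-similarity, and $\varepsilon$ is not explicit.

**Method.** A conformal map that is definitely nonlinear at most scales should have a fractal boundary. This principle is due to Jones and Makarov; see [Mak, Ro, BJ]. The difficulty is to prove nonlinearity uniformly at small scales.

In §3 a Phragmén–Lindelöf argument shows that, at typical points and scales, trace functions stay bounded a definite distance *beyond* the boundary. The Markov identity then forbids a flat limit. This settles $d=1$ in §4.

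In §§5–6 we nearly pinch $d-1$ curves and fix their traces. Brock's volume estimate shows that the one-dimensional construction then survives down to scale $r$, for a set of traces whose volume is at least a negative power of $\log(1/r)$.

## 2. Results used

Each $\varphi\in Q$ has a holonomy representation. We lift it to $\rho_\varphi:\pi_1S\to SL_2(\mathbb C)$, holomorphically in $\varphi$. Hyperbolic length on $X$ is written $\ell_X$.

**(F1) Bers' inequality** [Be]. Let $\gamma$ be an essential, nonperipheral simple closed curve and let $X\in\mathcal T$. Conjugate $\rho_{\beta(X)}(\gamma)$ to $z\mapsto e^Lz$. Here $L=L_\gamma(X)$ is holomorphic in $X$ and is positive at the Fuchsian point. Put $\Omega_\gamma=2\pi i/L$.

The substitution $z=e^{L\xi}$ identifies the quotient torus $\mathbb C^*/\langle\gamma\rangle$ with $\mathbb C/(\mathbb Z+\Omega_\gamma\mathbb Z)$. The domain of discontinuity projects to two disjoint annuli, homotopic to the horizontal circles, of moduli $\pi/\ell_X(\gamma)$ and $\pi/\ell_Y(\gamma)$. Hence
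$$\operatorname{Im}\Omega_\gamma\ge\pi/\ell_X(\gamma),\qquad |L_\gamma|\le2\ell_X(\gamma).$$

**(F2) Noded surfaces** (Maskit, Marden, Abikoff [Mas, Md, Ab]). The map $\beta$ extends continuously and injectively to the augmented Teichmüller space. A surface $X_0$ noded along a multicurve is sent to the regular b-group in which that multicurve is parabolic and whose noninvariant components uniformize the pieces of $X_0$. The stabilizers of these components are quasi-Fuchsian.

**(F3) Density of cusps** (McMullen [Mc]). Maximal cusps, which are the images of surfaces noded along pants decompositions, are dense in $\partial\mathcal B$.

**(F4) Holonomy** (Hejhal, Earle, Hubbard; see [He], and [Lu, Se] for punctures). Holonomy is a local biholomorphism from the bundle of bounded projective structures over Teichmüller space to the $2d$-dimensional character variety with parabolic punctures.

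**(F5) Volume** (Brock [Br]). Suppose pants decompositions $P,P'$ have lengths at most $\ell$ on $X,Y$ respectively. Then the convex core of the quasi-Fuchsian manifold of $(X,Y)$ has volume
$$V(X,Y)\le C(S,\ell)\bigl(1+d_{\rm pants}(P,P')\bigr).$$

**(F6) Lengths** (Thurston [Th, Theorem 3.1]). If two marked finite-area hyperbolic structures satisfy $\ell_X\le\ell_{X'}$ on all simple closed curves, then $X=X'$.

**(F7) Polynomial convexity** (Shiga [Sh]). The polynomial hull of a compact subset of $\mathcal B$ lies in $\mathcal B$.

**(F8) The Carleman–Tsuji estimate** [Ts, Theorem III.67 and its corollary]. Let $J\subset\mathbb C$ be a continuum that meets every circle $|z|=x$ with $0<x<r$. Let $\vartheta(x)$ be the angular measure of the intersection. Brownian motion started at $z_0$, with $|z_0|<r/4$, reaches $|z|=r$ before $J$ with probability at most
$$C\exp\Bigl(-\pi\int_{2|z_0|}^{r/2}\frac{dx}{x(2\pi-\vartheta(x))}\Bigr).$$

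We also use Koebe's theorems, the collar lemma, the Littlewood–Paley inequality, and the equidistribution of large circles in the modular surface, which is uniform for centres in a compact set [EM].

## 3. A branching theorem

Give $\mathbb H$ the metric of curvature $-1$. Hyperbolic balls are written $B(\tau,r)$ and Euclidean discs $D(z,r)$. If $D$ is a disc, $aD$ is the concentric disc with $a$ times the radius.

A point of $\mathbb H$ is *$A$-thick* if it is within distance $A$ of $SL_2(\mathbb Z)\cdot i$. For $\gamma=p/q\in\mathbb Q\cup\{\infty\}$ in lowest terms, put
$$|\gamma|_\tau=|q\tau-p|/\sqrt{\operatorname{Im}\tau}.$$
The function $\log|\gamma|_\tau$ is $\frac12$-Lipschitz in $\tau$.

Let $C_0$ be an absolute constant, to be specified in §4.

**Definition.** A *trace family of defect $\kappa$* consists of open sets $O\subset\mathbb H$ and $\Delta\subset\mathbb C$, a holomorphic map $h:O\to\Delta$, and holomorphic functions $F_\gamma$ on $\Delta$, indexed by $\gamma\in\mathbb Q\cup\{\infty\}$, satisfying two conditions.

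**(T1)** For $\tau\in O$ we have $\log|F_\gamma(h(\tau))/4|\le C_0|\gamma|_\tau$. If $|\gamma|_\tau\le1$, then also $|F_\gamma(h(\tau))-4|\le C_0|\gamma|_\tau^4$.

**(T2)** For adjacent Farey triangles $(a,b,c)$ and $(a,b,c')$,
$$|(F_a+F_b+F_c)^2-F_aF_bF_c|\le\kappa(1+|F_a|+|F_b|+|F_c|),$$
$$|F_c+F_{c'}-F_aF_b+2F_a+2F_b|\le\kappa.$$

The definition is invariant under $SL_2(\mathbb Z)$ and under complex affine changes of the coordinate on $\Delta$.

Put $\delta(\tau)=|h'(\tau)|\operatorname{Im}\tau$. When we say that $h$ is univalent on a set, we include the assertion that the set lies in $O$. If $h$ is univalent on $B(\tau,1)$, Koebe's theorem gives
$$h(B(\tau,1))\supset D(h(\tau),\delta(\tau)/5).\tag{1}$$

We say that $\tau$ is *$(K,U)$-bounded* if the disc $D(h(\tau),K\delta(\tau))$ lies in $\Delta$, and $\log|F_\gamma/4|\le U|\gamma|_\tau$ on this disc for every $\gamma$.

### 3.1. Flat limits do not exist

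**Lemma 1.** *Let $G_\gamma$ be holomorphic functions on $\mathbb H$ satisfying (T1) and (T2), with $h=\mathrm{id}$ and $\kappa=0$. Then no rational boundary point has a neighbourhood to which all the $G_\gamma$ extend holomorphically.*

*Proof.* Suppose otherwise, and move the point to $\infty$. By (T1), $G_\infty=4+O(\tau^{-2})$. By (T2), the sequence $G_k(\infty)$, $k\in\mathbb Z$, has second difference $-8$. After an integer translation we may therefore assume $G_0(\infty)G_1(\infty)\ne0$.

Near $\infty$, choose square roots $x,y_0,y_1$ of $G_\infty,G_0,G_1$ such that $x(\infty)=2$ and
$$x^2+y_0^2+y_1^2=xy_0y_1.$$
Define $y_{k+1}=xy_k-y_{k-1}$. This recurrence preserves the displayed identity, so $y_{k+1}y_{k-1}=x^2+y_k^2$. Then (T2) gives $y_k^2=G_k$ by induction.

Write $x=2\cosh w$, where $w^2$ is holomorphic at $\infty$ and is $O(\tau^{-2})$. Solving the recurrence gives
$$y_k=y_0\cosh kw+u\,\frac{\sinh kw}{\sinh w},\qquad u=y_1-\tfrac12xy_0,\qquad u(\infty)^2=-4.$$
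On the other hand, for $0<s\le1$, (T1) gives
$$|y_k(k+is)^2-4|\le C_0s^2.\tag{2}$$

If $w^2=O(\tau^{-3})$, then $y_k(k+is)/k\to u(\infty)\ne0$ as $k\to\infty$. This contradicts (2).

Otherwise $w=a/(\tau+b+O(1/\tau))$ for constants $a\ne0$ and $b$. At $\tau=k+is$ this gives $kw=a-(is+b+o(1))w$. Since $y_k(k+is)$ is bounded, $\sinh a=0$. It follows that
$$y_k(k+is)\longrightarrow\pm\bigl(y_0(\infty)-u(\infty)(is+b)\bigr).$$
The limit is a nonconstant affine function $f(s)$. For such a function $f(s)^2-4$ cannot be $O(s^2)$ as $s\to0$. This again contradicts (2). ∎

**Lemma 2.** *Given $A$ and $U$, there is $R_0\ge2$ with the following property. Suppose a trace family has defect at most $1/R_0$. Suppose $\tau$ is $A$-thick and $(3,U)$-bounded, and $h$ is univalent on $B(\tau,R_0)$. Then for every Möbius map $\psi$ from $\mathbb D$ onto $\mathbb H$,*
$$\int_{\psi^{-1}B(\tau,1)}\Bigl|\frac{(h\circ\psi)''}{(h\circ\psi)'}\Bigr|^2\,d\mathrm{Area}\ge\frac1{R_0}.$$

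*Proof.* Take counterexamples with $R_0\to\infty$. Normalize so that the points $\tau$ converge, $h(\tau)=0$ and $\delta(\tau)=1$. Pass to a subsequence along which:

- the maps $h$ converge to a univalent map $h_\infty$ on $\mathbb H$;
- each $F_\gamma\circ h$ converges on $\mathbb H$ to a function $G_\gamma$, using (T1);
- each $F_\gamma$ converges on $D(0,3)$, using boundedness.

The functions $G_\gamma$ satisfy the hypotheses of Lemma 1.

The integrals tend to zero, so Cauchy's estimates show that the Schwarzian derivative of $h_\infty$ vanishes. Thus $h_\infty$ is Möbius, and every $G_\gamma$ extends to the open set $h_\infty^{-1}(D(0,3))\subset\widehat{\mathbb C}$.

By the Schwarz lemma, $\partial h_\infty(\mathbb H)$ comes within distance $2$ of $0$. So this open set meets $\mathbb R\cup\{\infty\}$ and contains a rational point. This contradicts Lemma 1. ∎

### 3.2. Bounds beyond the boundary

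Fix $\theta=1/100$. For a unit-speed geodesic segment $\tau(s)$, $0\le s\le t$, put $\Lambda(s)=\log\delta(\tau(s))+s$. Call the segment *$A$-regular* if $h$ is univalent on its open $1$-neighbourhood, the endpoint $\tau(t)$ is $A$-thick, and for all $s$,
$$|\Lambda(s)-\Lambda(0)|\le A+\theta s,\qquad |\Lambda(t)-\Lambda(s)|\le A+\theta(t-s).$$
The path $h(\tau(s))$ has speed $\delta(\tau(s))$. So a regular segment satisfies
$$\delta(\tau(s))\le e^{A-s/2}\delta(\tau(0)),\qquad |h(\tau(s))-h(\tau(0))|\le2e^A\delta(\tau(0)).\tag{3}$$

In the next lemma, the final bound does not depend on the initial bound $U_*$.

**Lemma 3.** *Given $A,K'\ge1$, there is a constant $U(A,K')$ with the following property. For every $U_*$ there is $t_0$ such that, in any trace family, an $A$-regular segment of length $t\ge t_0$ that starts at an $(8e^A,U_*)$-bounded point ends at a $(K',U(A,K'))$-bounded point.*

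*Proof.* In this proof, constants $C$ depend only on $A$ and $K'$. Normalize so that $h(\tau(t))=0$ and $\delta(\tau(t))=1$. Run the segment backwards, writing $z_v=h(\tau(t-v))$ and $\delta_v=\delta(\tau(t-v))$. Then
$$e^{-A+(1-\theta)v}\le\delta_v\le e^{A+(1+\theta)v}.$$
By (1) and univalence, $|z_v|\ge\delta_v/5$ for $v\ge1$. Put
$$J=\bigcup_{0\le v\le t}\overline D(z_v,\delta_v/10),\qquad \varrho=\delta_t/5,\qquad \alpha=\frac1{2(1-\theta)}.$$

Fix $\gamma$, and consider the subharmonic function $f=\log^+|F_\gamma/4|\,/\,|\gamma|_{\tau(t)}$. By (T1), $f\le Ce^{v/2}$ on the disc of $J$ with parameter $v$. By (3), the disc $\overline D(0,\varrho)$ lies in the disc on which the initial bound holds, so $f\le U_*e^{t/2}$ there. Therefore
$$f(z)\le C(1+|z|)^\alpha\ \text{ on }J,\qquad f\le CU_*\varrho^\alpha\ \text{ on }\overline D(0,\varrho).\tag{4}$$

Let $\vartheta(x)$ be the angular measure of $J\cap\{|z|=x\}$. For $v\ge1$ we have $\vartheta(|z_v|)\ge\delta_v/(5|z_v|)$. Hence $\log|z_v|$ has speed at most $5\vartheta(|z_v|)$.

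Put $r_1=e^{A+2}$, so that $|z_v|\le r_1$ for $v\le1$. Let $r_1<r\le\varrho$. The path reaches radius $r$ by time $2\log r+C$. Changing variables along the path gives
$$\int_{r_1}^r\frac{dx}{x\,\vartheta(x)}\le10\log r+C.$$
Since $\vartheta\ge\frac15-\frac1{100\vartheta}$, it follows that
$$\int_{r_1}^r\vartheta(x)\,\frac{dx}x\ge\tfrac1{10}\log r-C.$$

Now apply (F8), using $\frac{\pi}{2\pi-\vartheta}\ge\frac12+\frac{\vartheta}{4\pi}$. Brownian motion started in $D(0,K')$ reaches radius $r\le\varrho$ before hitting $J$ with probability at most $Cr^{-\alpha'}$, where
$$\alpha'=\frac12+\frac1{40\pi}>\frac{50}{99}=\alpha.$$

Stop the motion on $J\cup\{|z|=\varrho\}$. Subharmonicity and (4) give, on $D(0,K')$,
$$f\le C\sum_{k\ge0}2^{k(\alpha-\alpha')}+CU_*\varrho^{\alpha-\alpha'}.$$
Finally $\varrho\ge e^{-A+t/2}/5$. So for large $t$ we have $\varrho>4K'$, and the last term is at most $1$. ∎

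### 3.3. Random segments

Suppose $h$ is univalent on $B(\tau,t+2)$. Choose a Möbius map $\psi$ from $\mathbb D$ onto $\mathbb H$ with $\psi(0)=\tau$. Put $b=\log(h\circ\psi)'$ and $r_s=\tanh(s/2)$.

The *random segment* from $\tau$ is $\tau(s)=\psi(r_se^{i\phi})$, with $\phi$ uniformly distributed. Write $b_s=b(r_se^{i\phi})$. Then
$$\Lambda(s)=\operatorname{Re}b_s+O(1).\tag{5}$$

We claim that, with an absolute constant $C$,
$$\mathbb E|b_{s'}-b_s|^4\le C(1+s'-s)^2\qquad(0\le s\le s'\le t).\tag{6}$$
For $|\xi|\le r_t$, Koebe's theorem gives $|b'(\xi)|\le C/(1-|\xi|)$ and $|b''(\xi)|\le C/(1-|\xi|)^2$. Consider $f(\xi)=b(r_{s'}\xi)-b(r_s\xi)$ on $\mathbb D$, and put $x=1-|\xi|$. Then
$$|f'(\xi)|\le C\min(e^{s'},\,x^{-1},\,e^{-s}x^{-2}).$$
So $\int_0^1|f'|^2x\,dx\le C(1+s'-s)$ on every radius. Since $f(0)=0$, the Littlewood–Paley inequality in $L^4$ gives (6).

**Lemma 4.** *For every $\eta>0$ there is $A\ge1$ with the following property. For every $M$ there is $t_1$ such that, if $\tau$ is $M$-thick, $t\ge t_1$, and $h$ is any univalent function on $B(\tau,t+2)$, then the random segment of length $t$ is $A$-regular with probability at least $1-\eta$.*

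*Proof.* The function $\Lambda$ is Lipschitz with an absolute constant. For large $A$ it therefore suffices to check the two inequalities, with $A/2$ in place of $A$, when $s$ or $t-s$ respectively is an integer. By (5) and (6), one of them fails with probability at most
$$C\sum_{k\ge0}\frac{(1+k)^2}{(A/2+\theta k)^4}.$$
This tends to $0$ as $A\to\infty$.

By equidistribution, the probability that the endpoint is not $A$-thick converges as $t\to\infty$, uniformly over $M$-thick $\tau$. The limit is the normalized area of the non-$A$-thick part of the modular surface, which also tends to $0$ as $A\to\infty$. ∎

Let $A_0$ be the constant of Lemma 4 for $\eta=1/2$.

### 3.4. Branching

**Proposition 5.** *There are absolute constants $A\ge A_0+1$, $R>T\ge3$ and $\varepsilon>0$ with the following property. Put $K=8e^A$ and $U=U(A,K)$. Call $\tau$ good if it is $A$-thick and $(K,U)$-bounded, and write $D_\tau=D(h(\tau),K\delta(\tau))$.*

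*Suppose a trace family has defect at most $1/R$, the point $\tau$ is good, and $h$ is univalent on $B(\tau,R)$. Then there are good points $\tau_1,\dots,\tau_k$, with $k\ge2$, at distance $T$ from $\tau$, such that:*

- *the discs $2D_{\tau_j}$ are pairwise disjoint and lie in $\frac12D_\tau$;*
- *$\delta(\tau_j)\ge e^{-T}\delta(\tau)$ for each $j$;*
- *$\sum_j\delta(\tau_j)^{1+\varepsilon}\ge\delta(\tau)^{1+\varepsilon}$.*

*Proof.* Let $R_0$ be given by Lemma 2 for $A_0$ and $U(A_0,3)$. We choose $A$ first and then $T$, and we put $R=T+R_0$.

*Step 1: a variance bound independent of $A$.* Let $A\ge A_0+1$ be arbitrary for now. By Lemmas 3 and 4 there is $t_2=t_2(A)$ such that, for $t_2\le s\le T$, the point $\tau(s)$ is $A_0$-thick and $(3,U(A_0,3))$-bounded with probability at least $1/2$.

Among such points on the circle of radius $s$, we can choose at least $ce^s$ whose unit balls are disjoint. By Lemma 2, each ball contributes at least $1/R_0$ to $\int|b'|^2$. If $s\le T-2$, then $\log(r_T/|\xi|)\ge ce^{-s}$ on these balls, viewed in $\mathbb D$. Sum over the even integers $s\in[t_2,T-2]$. Green's formula gives
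$$\mathbb E|b_T-b_0|^2=\frac2\pi\int_{|\xi|<r_T}|b'(\xi)|^2\log\frac{r_T}{|\xi|}\,d\mathrm{Area}\ge c_1T$$
whenever $T\ge2t_2+8$. The constant $c_1>0$ depends only on $R_0$, and not on $A$.

*Step 2: the choice of $A$.* Let $Z=T^{-1/2}\operatorname{Re}(b_T-b_0)$. Then $\mathbb EZ=0$ and $\mathbb EZ^2\ge c_1/2$. By (6), $\mathbb EZ^4\le C$. Hölder's inequality bounds $\mathbb EZ^+=\frac12\mathbb E|Z|$ from below. Cauchy–Schwarz then gives constants $a,\eta>0$, independent of $A$, with
$$\mathbb P(Z>a)\ge2\eta.$$

Now fix $A\ge A_0+1$ so that Lemma 4 holds for this $\eta$. For large $T$, with probability at least $\eta$, the segment is $A$-regular and $Z>a$. Let $\tau'$ be the endpoint of such a segment. For large $T$ it is good, by Lemma 3, and $2D_{\tau'}\subset\frac12D_\tau$, by (3). By (5),
$$\delta(\tau')/\delta(\tau)\ge ce^{-T+a\sqrt T}.$$

*Step 3: selection.* Choose at least $ce^T$ of these endpoints with disjoint unit balls. Their ratios $\delta(\tau')/\delta(\tau)$ lie in $[e^{-T},1]$. So at least $ce^T/T$ of the ratios lie in a single interval $[\lambda,2\lambda]$, where $\lambda\ge ce^{-T+a\sqrt T}$.

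For these points the discs $D(h(\tau'),\lambda\delta(\tau)/5)$ are disjoint, by (1). So each disc $2D_{\tau'}$ meets at most $CK^2$ of the others. Hence we can keep $k\ge ce^T/T$ points whose doubled discs are disjoint.

Fix $T$ so large that $k\lambda\ge2$ and $\lambda\ge e^{-T}$. With $\varepsilon=(\log2)/T$ we get $k\lambda^{1+\varepsilon}\ge1$. ∎

We call the $\tau_j$ the *children* of $\tau$. Start from a good point $\tau_*$ whose disc has radius $r_*\le1$, and iterate as long as the proposition applies. Radii shrink by a factor of at least $4$ in each generation.

For small $r$, stop each branch at its first disc of radius at most $e^Tr$. This takes at most $\log(1/r)$ generations. The *stopped discs* have radii in $(r,e^Tr]$ and disjoint doubles, and
$$\#\{\text{stopped discs}\}\ge\bigl(e^{-T}r_*/r\bigr)^{1+\varepsilon}.\tag{7}$$

## 4. Traces, and the case $d=1$

Let $W\subset S$ be an essential one-holed torus or four-holed sphere. Its holes may be punctures of $S$.

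Identify the Teichmüller space of finite-area structures on $W$ with $\mathbb H$, as follows. The surface $W_\tau$ is either the torus $\mathbb C/(\mathbb Z+\tau\mathbb Z)$ punctured at $0$, or its quotient by $\pm1$ punctured at the four branch points. The simple closed curve $p/q$ has direction $q\tau-p$.

The extremal length of $\gamma$ on $W_\tau$ is $|\gamma|_\tau^2$ or $2|\gamma|_\tau^2$. So its hyperbolic length satisfies
$$\ell_\tau(\gamma)\le C\min(|\gamma|_\tau,|\gamma|_\tau^2).\tag{8}$$

We now define entire functions $F_\gamma$ on $Q$. Below, $x,y,z,z'$ denote the traces of the four curves of two adjacent Farey triangles.

*One-holed torus.* Put $F_\gamma=\operatorname{tr}^2\rho_\varphi(\gamma)$. The trace identities are $z+z'=xy$ and
$$x^2+y^2+z^2-xyz=2+\operatorname{tr}\partial W.$$

*Four-holed sphere.* Multiply the restriction of $\rho_\varphi$ to $\pi_1W$ by a fixed sign character, so that the four boundary traces are negative at the Fuchsian point. All simple curves in $W$ then have negative trace there. Put $F_\gamma=2-\operatorname{tr}\rho_\varphi(\gamma)$. The Fricke identities are $z+z'=e_3-xy$ and
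$$x^2+y^2+z^2+xyz=e_1x+e_2y+e_3z+e_0.$$
The $e_j$ are polynomials in the boundary traces. When all boundary traces equal $-2$, we have $e_1=e_2=e_3=8$ and $e_0=-28$.

In both cases, substitution gives (T2) with $\kappa=0$ when the boundary traces equal $-2$. In general it gives (T2) with $\kappa\to0$ as the boundary traces tend to $-2$.

On $\mathcal B$, each boundary trace equals $-2\cosh(L/2)$, where $L=0$ at a puncture. The function $F_\gamma$ equals $4\cosh^2(L_\gamma/2)$ for the torus and $4\cosh^2(L_\gamma/4)$ for the sphere. By (F1) and (8), there is an absolute constant $C_0$ such that
$$\ell_X(\gamma)\le2\ell_\tau(\gamma)\quad\Longrightarrow\quad F_\gamma(\beta(X))\text{ satisfies the bounds in (T1) at }\tau.\tag{9}$$
This is the constant $C_0$ of §3.

Finally, the curve $p/q$ has word length $O(|p|+|q|)$. So for each $\tau_0$ and each compact subset of $Q$, there is $U_*$ such that on that subset
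$$\log|F_\gamma/4|\le U_*|\gamma|_{\tau_0}\quad\text{for all }\gamma.\tag{10}$$

**Proof of the Theorem for $d=1$.** Here $W=S$. The map $h=\beta$, with $O=\mathbb H$ and $\Delta=Q\cong\mathbb C$, gives a trace family of defect $0$. Since $h$ is univalent, $\delta(\tau)$ is comparable to $\operatorname{dist}(h(\tau),\partial\mathcal B)$.

Choose $\tau_0$ such that $D_{\tau_0}$ is small and lies in $\mathcal U$. By (10), $\tau_0$ is $(K,U_*)$-bounded for some $U_*$. By Lemmas 3 and 4 and (3), a long regular segment from $\tau_0$ ends at a good point $\tau_*$ with $D_{\tau_*}\subset\mathcal U$.

Iterate Proposition 5 forever. The nested discs define a Cantor set in $\partial\mathcal B\cap\mathcal U$. Give the first disc mass $1$, and divide the mass of each disc among its children in proportion to $\delta^{1+\varepsilon}$. A disc of the construction with radius $r'$ then has mass at most $(r'/r_*)^{1+\varepsilon}$.

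Any disc of radius $r$ meets a bounded number of stopped discs, so its mass is $O(r^{1+\varepsilon})$. By the mass distribution principle, the Cantor set has Hausdorff dimension at least $1+\varepsilon$. This gives all three assertions for $d=1$.

For the Maskit slice, traces are polynomials in the slice parameter. The invariant component uniformizes $W_\tau$, so $|L_\gamma|\le2\ell_\tau(\gamma)$ as in (F1), with $L_\gamma=0$ for the pinched curve. The same proof applies. ∎

## 5. Large holomorphic discs with constant traces

From now on $d\ge2$. Constants $c,C$ may depend on $S$, $Y$ and the curves chosen. The constants of Proposition 5 remain absolute.

### 5.1. Tubes and volume

Relations between the shape of a Margulis tube and the surrounding geometry go back to Minsky [Min]. We need the following version, whose error is additive.

**Lemma 6.** *There are absolute constants $\ell_0>0$ and $C$ such that, if $\gamma$ is a simple closed curve with $\ell_X(\gamma)\le\ell_0$, then*
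$$\operatorname{Im}\Omega_\gamma(X)\le\frac\pi{\ell_X(\gamma)}+\frac\pi{\ell_Y(\gamma)}+C\bigl(1+V(X,Y)\bigr).$$

*Proof.* Consider the horizontal circles in the torus of (F1). Those contained in one of the two annuli form a band, possibly empty, whose height is at most the modulus of that annulus. The remaining circles form at most two bands. So there is a band of height
$$w\ge\tfrac12\Bigl(\operatorname{Im}\Omega_\gamma-\frac\pi{\ell_X(\gamma)}-\frac\pi{\ell_Y(\gamma)}\Bigr)$$
in which every horizontal circle meets the image of the limit set.

Fix a large absolute constant $s_0$, and then take $\ell_0$ small. Recall that $|L|\le2\ell_0$. In the upper half-space, consider the points
$$(z,y)=\bigl(e^{L\xi},\ s|Le^{L\xi}|\bigr),\qquad s_0\le s\le2s_0,$$
where $\xi$ lies in the band, at distance at least $5s_0$ from its edges.

These points lie in the convex hull of the limit set. Indeed, $\infty$ is a limit point. So if $(z,y)$ were outside the hull, then $z$ would lie in a disc of radius $y$ missing the limit set. The exponential map is nearly a similarity on $D(\xi,5s_0)$. Hence $D(\xi,5s_0)$ would contain a disc of radius $1$ missing the lifted limit set. This is impossible, since every horizontal segment of length $1$ in the band meets that set.

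The element $\gamma$ moves each of these points by at most $1/s_0+|L|$, which is less than the Margulis constant. So their quotient by $\langle\gamma\rangle$ embeds in the convex core. In the coordinates $(\xi,s)$, the volume form is $s^{-3}\,ds\,d\mathrm{Area}(\xi)$. Therefore $V(X,Y)\ge c(w-10s_0)$. ∎

### 5.2. Plumbing

Fix a pants decomposition $\gamma_0,\dots,\gamma_{d-1}$ of $S$. Cutting along $\gamma_1,\dots,\gamma_{d-1}$ leaves some pairs of pants and one piece $W$ as in §4. Give $\gamma_0\subset W$ the slope $\infty$. Let $X_0(\tau)$ be the noded surface made of $W_\tau$ and thrice-punctured spheres.

Choose a local coordinate $x$ at each puncture that belongs to a node. On the thrice-punctured spheres, use fixed coordinates. On $W_\tau$, use the centred flat coordinate in the torus case and its square in the sphere case.

Let $u$ be the standard cusp coordinate, in which the hyperbolic metric is $|du|/(|u|\log|1/u|)$. The cusp neighbourhoods $|u|<e^{-\pi}$ are embedded and disjoint, and they meet no simple closed geodesic.

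Put $N=1+\operatorname{dist}(i,\tau)$. Nonzero vectors of $\mathbb Z+\tau\mathbb Z$ have length at least $e^{-N}$, and the lattice contains $1$. The Schwarz lemma and Koebe's theorem therefore give $\log|du/dx|=O(N)$ at the puncture. So we can choose $\varrho=e^{-CN}$ such that $\{|x|\le\varrho\}$ lies in $\{|u|<e^{-2\pi}\}$, and $\log|u|=\log|x|+O(N)$ there.

For a large constant $C_1$, let
$$\mathcal P=\{(\omega,\tau)\in\mathbb C^{d-1}\times\mathbb H:\ \operatorname{Im}\omega_j>C_1N\text{ for all }j\}.$$
Put $\sigma_j=e^{2\pi i\omega_j}$. At the $j$th node, remove the two discs $|x^\pm|<|\sigma_j|^{1/2}$ and glue by $x^+x^-=\sigma_j$. This gives a holomorphic family over the contractible domain $\mathcal P$, and hence a holomorphic map $X:\mathcal P\to\mathcal T$. We choose the marking so that the plumbing curves are the $\gamma_j$ and the slopes on $W$ are preserved.

**Lemma 7.** *If $C_1$ is large, the surface $X=X(\omega,\tau)$ has the following properties.*

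*(a) For every simple closed curve $\gamma$ in $W$, $\ell_X(\gamma)\le2\ell_\tau(\gamma)$. The factor $2$ can be replaced by one tending uniformly to $1$ as $\min_j\operatorname{Im}\omega_j/N\to\infty$.*

*(b) $|\operatorname{Im}(\Omega_{\gamma_j}(X)-\omega_j)|\le CN$ for $1\le j\le d-1$.*

*Proof.* (a) The part of $W_\tau$ that we keep embeds conformally in $X$. At distance at least $s$ from the removed discs, its own hyperbolic metric is at most $\coth(s/2)$ times that of $W_\tau$. The removed discs satisfy $\log|1/u|\ge\pi\operatorname{Im}\omega_j-CN$, so they are far from every simple closed geodesic. The Schwarz lemma gives (a).

(b) We first show that
$$\pi/\ell_X(\gamma_j)=\operatorname{Im}\omega_j+O(N).\tag{11}$$
The plumbing annulus $|\sigma_j|/\varrho<|x^+|<\varrho$ has modulus $\operatorname{Im}\omega_j-O(N)$. This gives the lower bound.

For the upper bound we build a test metric. Let $\mu$ be the hyperbolic metric of $X_0(\tau)$, replaced by the flat metric $|du|/(\pi|u|)$ in the cusp neighbourhoods of the nodes. In the cyclic cover of such a cusp, $\mu\ge|du|/(\pi|u|)$ everywhere. So every loop homotopic to that cusp has $\mu$-length at least $2$.

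Let $X'$ be the complement in $X$ of all the plumbing annuli. Let $X''$ be its $1$-neighbourhood for $\mu$. Then $X''$ embeds in $X$ and has $\mu$-area $O(N)$.

On $X$, take the maximum of two metrics, each extended by zero: the metric $\mu$ on $X''$, and $|dx^+|/(2\pi|x^+|)$ on the $j$th plumbing annulus. The resulting area is at most $\operatorname{Im}\omega_j+CN$.

A loop homotopic to $\gamma_j$ either lies in the $j$th plumbing annulus, or lies in $X''$, or meets $X'$ and leaves $X''$. In each case its length is at least $1$. So every embedded annulus with core $\gamma_j$ has modulus at most $\operatorname{Im}\omega_j+CN$. The standard collar has modulus at least $\pi/\ell_X(\gamma_j)-1$, and (11) follows.

By (a) and (11), the curves $\gamma_1,\dots,\gamma_{d-1}$ and a shortest curve of $W_\tau$ form a pants decomposition of bounded length on $X$. When $\tau$ moves a unit distance, its shortest curve moves a bounded distance in the Farey graph. So this decomposition is at pants distance $O(N)$ from a fixed one. By (F5), $V(X,Y)\le CN$. Now (F1), Lemma 6 and (11) give (b). ∎

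### 5.3. The discs

We need a holomorphic map $\Pi:\mathcal T\to\mathbb H$ such that
$$\ell_{\Pi(X)}(\gamma)\le\ell_X(\gamma)\quad\text{for all simple closed curves }\gamma\subset W.\tag{12}$$
It is obtained as in Maskit's embedding. Apply (F2) with the two sides exchanged. This gives a b-group whose invariant component uniformizes a point of $\mathcal T$, and whose other side is noded along $\gamma_1,\dots,\gamma_{d-1}$. Deform it by Beltrami coefficients supported on the invariant component, so that this component uniformizes $X$.

The subgroup $\pi_1W$ is quasi-Fuchsian. One of its two components contains the invariant component, and we let $W_{\Pi(X)}$ be the quotient of that component. The map $\Pi$ is holomorphic, because it is induced by a linear map of Beltrami coefficients. The Schwarz lemma gives (12).

Write $\beta_0(\tau)=\beta(X_0(\tau))$.

**Proposition 8.** *Let $n$ be large and put $H=n^3$. For every $\Omega\in\mathbb C^{d-1}$ with $|\Omega_j-iH|<H/4$ for all $j$, there is a holomorphic map $X_\Omega:B(i,n)\to\mathcal T$ such that:*

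*(i) $\Omega_{\gamma_j}(X_\Omega(\tau))=\Omega_j$ for $1\le j\le d-1$;*

*(ii) $\ell_{X_\Omega(\tau)}(\gamma)\le2\ell_\tau(\gamma)$ for all simple closed curves $\gamma\subset W$.*

*Moreover, as $n\to\infty$, uniformly in $\Omega$:*

*(iii) for each fixed $M$, $\operatorname{dist}(\Pi(X_\Omega(\tau)),\tau)\to0$ uniformly over the $M$-thick points $\tau\in B(i,n)$;*

*(iv) $\beta\circ X_\Omega\to\beta_0$ locally uniformly on $\mathbb H$.*

*Proof.* Put $\Phi_j(\omega,\tau)=\Omega_{\gamma_j}(X(\omega,\tau))-\omega_j$. A holomorphic function whose imaginary part is bounded in absolute value by $a$ is $Ca$-Lipschitz for the Kobayashi metric. We apply this twice, using Lemma 7(b).

First fix $\tau=i$. We get $|\Phi(\omega,i)|\le C\log H$ on the polydisc $|\omega_j-iH|\le H/2$.

Next fix $\omega$ in this polydisc. On $B(i,n+1)$ we have $|\operatorname{Im}\Phi|\le Cn$. In the intrinsic hyperbolic metric of that ball, $B(i,n)$ has radius $n+O(1)$. Hence
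$$|\Phi(\omega,\tau)|\le Cn^2=o(H)\qquad\text{for }\tau\in B(i,n).$$

By Cauchy's estimates, $\omega\mapsto\Omega-\Phi(\omega,\tau)$ is a contraction of the polydisc $|\omega_j-iH|\le H/3$ into itself. Its fixed point $\omega(\tau)$ is holomorphic in $\tau$. Put $X_\Omega(\tau)=X(\omega(\tau),\tau)$. Then (i) holds, and (ii) is Lemma 7(a).

For (iii), Lemma 7(a) and (12) give $\ell_{\Pi(X_\Omega(\tau))}\le(1+o(1))\ell_\tau$ on all simple closed curves of $W$. Use $SL_2(\mathbb Z)$ to move $\tau$ into a fixed compact set. The other point then also stays in a compact set. By (F6), the two points have the same limit along any convergent subsequence.

For (iv), fix $\tau$. The surfaces $X_\Omega(\tau)$ tend to $X_0(\tau)$ in the augmented Teichmüller space. Apply (F2) and Montel's theorem. ∎

## 6. Proof of the Theorem for $d\ge2$

**Step 1: coordinates.** By (F3), $\mathcal U$ contains a maximal cusp $\varphi_*$. Apply §5 to its pants decomposition $\gamma_0,\dots,\gamma_{d-1}$. Put $\zeta_j=\operatorname{tr}^2\rho_\varphi(\gamma_j)-4$.

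We claim that $\zeta_0,\dots,\zeta_{d-1}$ are local coordinates on $Q$ at $\varphi_*$. On each pair of pants the representation is irreducible, and its boundary traces can be varied freely. Near a parabolic, matrices of equal trace are conjugate by matrices that depend holomorphically on them. So these variations can be glued together. Thus the $\zeta_j$ define a submersion on the character variety and, by (F4), on the bundle of projective structures.

Their common zero set in that bundle is therefore smooth of dimension $d$. Deforming the invariant component of $\varphi_*$ quasiconformally gives a holomorphic section of the bundle inside this zero set. So the zero set locally equals this section. It is therefore transverse to the fibre $Q$, which proves the claim.

Write $\zeta=(\zeta_1,\dots,\zeta_{d-1})$. By (iv) and (F2), $\beta_0$ is an injective holomorphic map into $\{\zeta=0\}$. It omits $\varphi_*$, and $\beta_0(iy)\to\varphi_*$ as $y\to\infty$. So its image lies in an irreducible analytic curve that is smooth at $\varphi_*$.

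The universal cover of the normalization of this curve is a disc or a plane. Lift $\beta_0$ to it. This gives a univalent function $h_0:\mathbb H\to\mathbb C$, which we normalize so that $h_0(iy)\to0$. Note that $h_0$ omits $0$.

The coordinate of the cover is a local coordinate on the curve near $\varphi_*$. Extend it to a holomorphic function $z$ near $\varphi_*$ in $Q$. Then $(\zeta,z)$ are coordinates on a neighbourhood of the closure of a small polydisc
$$\mathcal N=\{|\zeta_j|<r_0,\ |z|<r_0\}\subset\mathcal U.$$
In these coordinates, $\beta_0(\tau)=(0,h_0(\tau))$ whenever $|h_0(\tau)|<r_0$.

**Step 2: trace families.** Let $n$ and $\Omega$ be as in Proposition 8. Along $\beta\circ X_\Omega$, the functions $\zeta_j=4\sinh^2(\pi i/\Omega_j)$, $j\ge1$, are constant and of size $O(H^{-2})$. As $\Omega$ varies, $\zeta$ covers a polydisc $Z_n$ of radius $cH^{-2}$. So
$$\operatorname{vol}(Z_n)\ge c\,n^{-12(d-1)}.\tag{13}$$

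Define
$$O=\{\tau\in B(i,n):\beta(X_\Omega(\tau))\in\mathcal N\},\qquad h=z\circ\beta\circ X_\Omega,\qquad\Delta=D(0,r_0).$$
Restrict the functions $F_\gamma$ of §4 to the slice $\{\zeta\}\times\Delta$. By (ii) and (9), this is a trace family. The boundary traces of $W$ tend to $-2$ as $\zeta\to0$, so the defect is at most $1/R$ for large $n$.

**Step 3: univalence.** We claim that there is $\delta_*>0$ such that the following holds for all large $n$ and all $\Omega$. Suppose $\tau\in O$ is $A$-thick and
$$\operatorname{dist}(i,\tau)\le n-R-2,\qquad |h(\tau)|\le r_0/2,\qquad\delta(\tau)\le\delta_*.$$
Then $B(\tau,R)\subset O$, and $h$ is univalent on this ball.

By (iii), $\Pi\circ X_\Omega$ is uniformly close to the identity on $B(\tau,R+2)$. It is therefore injective on $B(\tau,R+1)$. Since $\zeta$ is constant, $h$ is injective on $O\cap B(\tau,R+1)$.

The maps $\beta\circ X_\Omega$ are uniformly bounded, so they are uniformly Lipschitz on $B(i,n-1)$. Hence there is a fixed $c_*\in(0,1)$ such that $B(\tau',c_*)\subset O$ whenever $\tau'\in O\cap B(\tau,R)$ and $|h(\tau')|\le3r_0/4$. At such points, Koebe's theorem gives $|\nabla\log\delta|\le C/c_*$.

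Follow a geodesic of length less than $R$ from $\tau$. As long as $|h|\le3r_0/4$, the geodesic stays in $O$, and $h$ moves by at most $Re^{CR/c_*}\delta_*$. Choose $\delta_*$ so that this is less than $r_0/4$. Then $|h|$ never reaches $3r_0/4$, which proves the claim.

**Step 4: a first good point.** Take $\tau_0=iy$ with $y$ large. Then $h_0(\tau_0)$ is small. Since $h_0$ omits $0$, Koebe's theorem shows that $|h_0'(\tau_0)|\operatorname{Im}\tau_0$ is small as well. By (3) and Koebe's theorem, we can fix $y$ so that the following sets, defined using $h_0$, lie in $D(0,r_0/4)$:

- the disc $D_{\tau_0}$;
- the image of the $2$-neighbourhood of every $A_0$-regular segment starting at $\tau_0$.

Let $U_*$ be given by (10) for $\tau_0$ and $\overline{\mathcal N}$. By Lemma 4, $h_0$ has arbitrarily long $A_0$-regular segments from $\tau_0$. Fix a long one, with endpoint $\tau_*$.

By (iv), for large $n$ and every $\Omega$, this segment is $A$-regular for $h$, and $\tau_0$ is $(K,U_*)$-bounded. If the segment was chosen long enough, Lemma 3 and (3) show that $\tau_*$ is good, that $D_{\tau_*}\subset D(0,r_0/2)$, and that $\delta(\tau_*)\le\delta_*$. The radius of $D_{\tau_*}$ is bounded below independently of $n$ and $\Omega$.

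**Step 5: boundary points.** Let $r$ be small, and put $n=\lceil2T\log(1/r)\rceil$. Each generation moves a distance $T$ in $\mathbb H$. By Step 3, we may therefore apply Proposition 5 for $\log(1/r)+1$ generations, starting from $\tau_*$.

By (7), for each $\zeta\in Z_n$ we obtain at least $cr^{-1-\varepsilon}$ stopped discs. Each has radius greater than $r$, each has children, and their doubles are disjoint.

We claim that for every stopped disc $D_\tau$, the set $\{\zeta\}\times D_\tau$ meets $\partial\mathcal B$. Its centre lies in $\mathcal B$. Suppose the whole set lay in $\mathcal B$. Then $\Pi\circ\beta^{-1}$ would map it holomorphically into $\mathbb H$. A child $\tau'$ has $h(\tau')\in\frac12D_\tau$, so the Schwarz lemma would give
$$\operatorname{dist}\bigl(\Pi(X_\Omega(\tau)),\Pi(X_\Omega(\tau'))\bigr)\le\log3.$$
By (iii), the left side is at least $T-1\ge2$. This contradiction proves the claim.

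**Step 6: dimension.** Use the Euclidean metric in the coordinates $(\zeta,z)$. For each $\zeta\in Z_n$, the $r$-neighbourhood of $\partial\mathcal B\cap\mathcal N$ meets the slice over $\zeta$ in area at least $cr^{1-\varepsilon}$. By (13) and Fubini's theorem, this neighbourhood has volume at least
$$c\,r^{1-\varepsilon}\bigl(\log(1/r)\bigr)^{-12(d-1)}$$
for every small $r$. Thus $\partial\mathcal B\cap\mathcal U$ has lower Minkowski dimension at least $2d-1+\varepsilon$.

This holds for every open set meeting $\partial\mathcal B$. Suppose countably many closed sets cover $\partial\mathcal B\cap\mathcal U$. By Baire's theorem, one of them contains a nonempty relatively open subset of $\partial\mathcal B$. That set has upper Minkowski dimension at least $2d-1+\varepsilon$. So the packing dimension satisfies the same bound, and part 1 is proved.

**Step 7: measure.** Let $D$ be a stopped disc in the slice over $\zeta$. Consider a concentric circle between $D$ and $2D$.

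The circle is not contained in $\mathcal B$. Otherwise (F7) and the maximum principle would put $D$ in $\mathcal B$, contrary to Step 5.

The circle does meet $\mathcal B$. Indeed, let $\tau$ be the parent of $D$. The connected set $\{\zeta\}\times h(B(\tau,R))$ lies in $\mathcal B$. It joins the centre of $D$ to the centre of a sibling, which lies outside $2D$.

So every such circle meets $\partial\mathcal B$. Hence the part of $\partial\mathcal B$ in $2D$ has one-dimensional Hausdorff measure at least $r$. Sum over the stopped discs, and apply Eilenberg's coarea inequality to the projection $\zeta$. This gives
$$\mathcal H^{2d-1}(\partial\mathcal B\cap\mathcal N)\ge c\,r^{-\varepsilon}\bigl(\log(1/r)\bigr)^{-12(d-1)}.$$
Letting $r\to0$ proves part 2. ∎

## References

[Ab] W. Abikoff, *Degenerating families of Riemann surfaces*, Ann. of Math. 105 (1977). See also *Augmented Teichmüller spaces*, Bull. Amer. Math. Soc. 82 (1976).

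[Be] L. Bers, *On boundaries of Teichmüller spaces and on Kleinian groups I*, Ann. of Math. 91 (1970).

[BJ] C. Bishop and P. Jones, *Wiggly sets and limit sets*, Ark. Mat. 35 (1997).

[Br] J. Brock, *The Weil–Petersson metric and volumes of 3-dimensional hyperbolic convex cores*, J. Amer. Math. Soc. 16 (2003).

[EM] A. Eskin and C. McMullen, *Mixing, counting, and equidistribution in Lie groups*, Duke Math. J. 71 (1993).

[Go] D. Goodman, *Spirals in the boundary of slices of quasi-Fuchsian space*, Conform. Geom. Dyn. 10 (2006).

[GS] S. Gupta and H. Seshadri, *On domains biholomorphic to Teichmüller spaces*, Int. Math. Res. Not. (2020).

[He] D. Hejhal, *Monodromy groups and linearly polymorphic functions*, Acta Math. 135 (1975).

[KSWY] Y. Komori, T. Sugawa, M. Wada and Y. Yamashita, *Drawing Bers embeddings of the Teichmüller space of once-punctured tori*, Experiment. Math. 15 (2006).

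[LPW] J. Liu, X. Pu and L. Wang, *Local convexity obstructions for bounded realizations of Teichmüller space*, arXiv:2611.04653.

[Lu] F. Luo, *Monodromy groups of projective structures on punctured surfaces*, Invent. Math. 111 (1993).

[Mak] N. Makarov, *Probability methods in the theory of conformal mappings*, Leningrad Math. J. 1 (1990).

[Mar] V. Markovic, *Carathéodory's metrics on Teichmüller spaces and L-shaped pillowcases*, Duke Math. J. 167 (2018).

[Mas] B. Maskit, *On boundaries of Teichmüller spaces and on Kleinian groups II*, Ann. of Math. 91 (1970).

[Mc] C. McMullen, *Cusps are dense*, Ann. of Math. 133 (1991).

[Md] A. Marden, *The geometry of finitely generated Kleinian groups*, Ann. of Math. 99 (1974).

[Mi1] H. Miyachi, *Cusps in complex boundaries of one-dimensional Teichmüller space*, Conform. Geom. Dyn. 7 (2003).

[Mi2] H. Miyachi, *Bounded pluriharmonic functions and holomorphic functions on Teichmüller space*, arXiv preprint, December 2023.

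[Min] Y. Minsky, *The classification of punctured-torus groups*, Ann. of Math. 149 (1999).

[Ro] S. Rohde, *The boundary behavior of Bloch functions*, J. London Math. Soc. 48 (1993).

[Se] J. D. Sengupta, *On monodromy map*, Internat. J. Math. Math. Sci. 16 (1993).

[Sh] H. Shiga, *On analytic and geometric properties of Teichmüller spaces*, J. Math. Kyoto Univ. 24 (1984).

[Th] W. Thurston, *Minimal stretch maps between hyperbolic surfaces*, arXiv:math/9801039.

[Ts] M. Tsuji, *Potential Theory in Modern Function Theory*, Maruzen, 1959.
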